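\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PPP}{\operatorname{PPP}}

\title{The extremal process of the Ginzburg-Landau fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two dimensional gradient field with zero boundary condition and an even, uniformly convex potential $V$ with bounded second derivative. Belius and Wu found the leading order of its maximum. Schweiger, Wu and Zeitouni proved that the centered maximum is tight when $V''$ is Lipschitz, and conjectured that it converges to a randomly shifted Gumbel law. We prove this conjecture, with no regularity assumption on $V''$ and in general simply connected domains. We also show that the full extremal process converges to a decorated Cox process, directed by the same random measure as for the discrete Gaussian free field. The proof rests on a scale by scale coupling of the two fields, built from the Langevin dynamics.
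\end{abstract}

\section{Introduction}

\subsection{Model}

Throughout, the potential $V\in C^2(\R)$ satisfies
\begin{equation}\label{V}
V(x)=V(-x),\qquad 0<c_-\le V''(x)\le c_+<\infty .
\end{equation}
A \emph{lattice domain} is either $\Z^2$ or a finite subset of $\Z^2$ with connected complement. Functions on a lattice domain $U$ are extended by zero. For finite $U$, the Ginzburg-Landau field in $U$ has law
\[
\mu_U(d\phi)\ \propto\ \exp\Big[-\sum_{e}V(\nabla\phi(e))\Big]\prod_{x\in U}d\phi(x),
\]
where the sum runs over the unoriented edges that meet $U$. We write $|\cdot|$ for the sup norm, $B_R(x)$ for its closed balls in $\Z^2$, and $d_U(x)=\dist(x,\Z^2\setminus U)$.

Let $D\subset\R^2$ be a bounded simply connected domain. Let $D_N$ be lattice domains such that, for every $\epsilon>0$ and all large $N$,
\[
\{x:\dist(x/N,D^c)>\epsilon\}\subset D_N\subset\{x:\dist(x/N,D^c)>1/N\}.
\]
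The squares of \cite{BW,SWZ} correspond to $D=(-1,1)^2$, after shifting $N$ by one.

In Lemma \ref{lem:a} we construct an effective conductance $a=a(V)>0$. We set
\[
g=\frac1{2\pi a},\qquad \alpha=\frac2{\sqrt g},\qquad m_N=2\sqrt g\log N-\frac34\sqrt g\log\log N .
\]
By the discrete Gaussian free field (DGFF) in $U$ we mean the centered Gaussian field with covariance $(-a\Delta)^{-1}$ and zero boundary condition, where $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$.

\subsection{Results}

Let $Z^D$ be the random measure on $D$ that governs the extrema of the DGFF. It was constructed by Biskup and Louidor \cite{BL1,BL2}, is a multiple of the critical Liouville measure, and satisfies $0<Z^D(D)<\infty$ almost surely. Its law does not depend on $V$.

\begin{theorem}\label{thm:max}
Assume \eqref{V} and let $\phi$ have law $\mu_{D_N}$. There is a constant $c_V\in(0,\infty)$, depending only on $V$, such that for all $t\in\R$
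\[
\lim_{N\to\infty}\PP\Big(\max_{x\in D_N}\phi(x)-m_N\le t\Big)=\E\exp\big(-\alpha^{-1}c_V\,Z^D(D)\,e^{-\alpha t}\big).
\]
\end{theorem}

For the square and for Lipschitz $V''$, this is Conjecture 1.2 of \cite{SWZ}. It is a consequence of the next theorem, which describes all near-maximal values, their positions, and the shape of the field around them.

Fix $r_N\to\infty$ with $r_N/N\to0$. Call $x\in D_N$ a \emph{local maximum} of a field $\psi$ if $\psi(x)=\max_{B_{r_N}(x)}\psi$, and put
\[
\eta_N(\psi)=\sum_{x\text{ local maximum}}\delta_{x/N}\otimes\delta_{\psi(x)-m_N}\otimes\delta_{\psi(x)-\psi(x+\cdot)} .
\]
This is a point measure on $\overline D\times\R\times\R^{\Z^2}$. We test it against bounded continuous functions $f(x,h,\omega)$ that vanish when $h$ is below some level.

\begin{theorem}\label{thm:process}
Under the same assumptions there is a probability measure $\nu_V$ on $[0,\infty)^{\Z^2}$, depending only on $V$, such that
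\[
\eta_N(\phi)\longrightarrow \PPP\big(c_V\,Z^D(dx)\otimes e^{-\alpha h}dh\otimes\nu_V(d\omega)\big)\quad\text{in law}.
\]
Here the Poisson process is sampled conditionally on $Z^D$. Moreover, $\omega(0)=0$ and $\omega(z)\to\infty$ as $|z|\to\infty$, for $\nu_V$-almost every $\omega$.
\end{theorem}

Both theorems come from a coupling with the DGFF. For fields $\psi,\psi'$ on $D_N$ define
\[
H_t(\psi)=\{x\in D_N:\psi(x)\ge m_N-t\},\qquad
\err_t(\psi,\psi')=\max_{x\in H_t(\psi)\cup H_t(\psi')}|\psi(x)-\psi'(x)|,
\]
with $\max\emptyset=0$.

\begin{theorem}\label{thm:coupling}
For every finite lattice domain $U$ there is a coupling of $\phi\sim\mu_U$ with a DGFF $u$ in $U$ such that:
\begin{enumerate}
\item[(a)] $\E|\phi(x)-u(x)|^p\le C(p,c_-,c_+)$ for all $x\in U$ and all $p<\infty$;
\item[(b)] for $U=D_N$ and every $t$, the sequence $\err_t(\phi,u)$ is tight in $N$.
\end{enumerate}
\end{theorem}

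By (a), $\Var\phi(0)/\log N\to g$ in the square, so $g$ is the effective stiffness of \cite{BW}. The coupling also removes the $o(\log d_U(x))$ error from the exponent in the pointwise bound of \cite{BW}.

\begin{theorem}\label{thm:tail}
For each $\Lambda<\infty$ there is $C=C(\Lambda,c_-,c_+)$ such that, for every finite lattice domain $U$, every $x$ with $d_U(x)\ge2$ and every $0\le s\le\Lambda\log d_U(x)$,
\[
\mu_U(\phi(x)\ge s)\le C\exp\Big(-\frac{s^2}{2g\log d_U(x)}\Big).
\]
\end{theorem}

All four theorems remain true if $V'$ is only Lipschitz; see Remark \ref{rem:C11}.

\subsection{Historical survey}

\subsubsection{Ginzburg-Landau fields}

Naddaf and Spencer \cite{NS} derived the Gaussian scaling limit from the Helffer-Sj\"ostrand representation \cite{HS}. Giacomin, Olla and Spohn \cite{GOS} recast their argument in terms of a random walk in a dynamic environment. Miller \cite{M} treated bounded domains and proved an approximate harmonic coupling, assuming that $V''$ is Lipschitz. Algebraic rates of homogenization were obtained in \cite{AW,W} for H\"older or Lipschitz $V''$. Armstrong and Dario \cite{AD} studied the Langevin dynamics as a parabolic equation with noise. They observed that the noise can make up for a lack of regularity of $V''$, and used this to prove that the surface tension is $C^2$. Scaling limits for a large class of non-convex potentials were recently obtained in \cite{BCS}.

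\subsubsection{Extrema of log-correlated random fields}

For the DGFF, the leading order of the maximum is due to \cite{BDG}, tightness to \cite{BZ}, and convergence in law to \cite{BDZ}. The geometry of the near-maxima was studied in \cite{DZ}, and the extremal process was determined in \cite{BL1,BL2,BL3}.

For Ginzburg-Landau fields, Belius and Wu \cite{BW} proved that $\max\phi/\log N\to2\sqrt g$. Wu and Zeitouni \cite{WZ} proved tightness along a subsequence. The strongest previous result is that of Schweiger, Wu and Zeitouni \cite{SWZ}: in the square, $\max\phi-m_N$ is tight if $V''$ is Lipschitz. The proofs in \cite{BW,SWZ} use harmonic averages and Miller's coupling. We use neither, and we do not assume the results of these papers.

The idea of transferring extreme value results from the free field through a multiscale coupling comes from the work of Bauerschmidt and Hofstetter \cite{BH} on the sine-Gordon field; see also \cite{BGH,HZ}. In those models the difference of the two fields is continuous on the macroscopic scale. Here it fluctuates from site to site, so it enters the constant $c_V$ and the cluster law $\nu_V$.

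\subsection{Proof strategy}

We decompose the field in time rather than in space. Run the Langevin dynamics from zero during $[-T,0]$, and add to the result the part of the DGFF that is generated by the noise before time $-T$. This gives a field $\psi_T$, which is the DGFF for $T=0$ and the Ginzburg-Landau field for $T=\infty$. The main estimate, Theorem \ref{thm:step}, says that $\psi_{2T}(x)-\psi_T(x)$ is $O(T^{-\delta})$ in every $L^p$, uniformly up to the boundary.

To prove it we use the Clark-Ocone formula, which writes the field as a stochastic integral of conditional expectations of the Helffer-Sj\"ostrand heat kernel. (This formula was applied to such dynamics by Conlon and Fahim \cite{CF}.) Only the \emph{averaged} kernel then has to be homogenized. It is almost a semigroup, because the dynamics forgets its past, as one sees from the synchronous coupling of Funaki and Spohn \cite{FS}. We need only time integrals of $V''(\nabla\phi)$, and It\^o's formula expresses them through $V$ and $V'$. This is an instance of the It\^o-Tanaka trick \cite{FGP}, and it is the reason why no modulus of continuity of $V''$ enters.

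The increment $\psi_{2T}-\psi_T$ is independent of the Gaussian field above scale $2T$, and it exceeds $T^{-\delta/2}$ with probability smaller than any power of $T$. This allows us to sum the increments at the near-maximal points using only the tightness of a supercritical partition function of the DGFF. No barrier estimate is needed. Finally, for fixed $T$ the field $\psi_T$ is essentially a local random perturbation of a DGFF, and its extremal process can be read off from \cite{BL3}.

Section \ref{sec:tools} collects the tools and Section \ref{sec:dyn} studies the dynamics. Theorems \ref{thm:coupling} and \ref{thm:tail} are proved in Section \ref{sec:coupling}, and Theorems \ref{thm:max} and \ref{thm:process} in Section \ref{sec:conv}.

\subsection{Open question}

We obtain $\nu_V$ as a limit and do not describe it explicitly. For the DGFF, the cluster law is a pinned field with a logarithmic drift, conditioned to be nonnegative \cite{BL3}. It would be interesting to have a similar description of $\nu_V$ in terms of the infinite volume gradient Gibbs measure.

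\section{Tools}\label{sec:tools}

The positive constants $C,c,\kappa,\delta$ depend only on $c_\pm$ unless a subscript indicates otherwise, and may change from line to line. In particular $\delta$ never depends on $p$. We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$, with $p\ge2$, and $\|\cdot\|_{\ell^q}$ for sequence norms.

\subsection{Heat kernel estimates}

An \emph{environment} is a family of measurable functions $t\mapsto A_t(e)\in[c_-,c_+]$ indexed by the edges of $\Z^2$. For a lattice domain $U$, let $P_{s,t}=P^{A,U}_{s,t}$ be the matrix such that $w_t=P_{s,t}f$ solves
\[
\partial_tw_t(x)=\sum_{y\sim x}A_t(xy)\big(w_t(y)-w_t(x)\big)\ \text{ in }U,\qquad w_t=0\text{ off }U,\qquad w_s=f\text{ in }U.
\]
Thus $P_{s,t}=P_{r,t}P_{s,r}$. The row $P_{s,t}(x,\cdot)$ is the law at time $t-s$ of a walk $X$ started at $x$, which has jump rates $A_{t-r}$ at time $r$ and is killed on leaving $U$. The transpose of $P_{s,t}$ is the kernel of the time reversed environment. Put
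\[
\Gamma_t(z)=(1+t)^{-1}\exp\big(-\kappa|z|/\sqrt{1+t}\big).
\]

\begin{theorem}[Nash-Aronson estimates, {\cite[Appendix B]{GOS}}]
There is $\theta\in(0,1]$, depending only on $c_\pm$, such that for $U=\Z^2$ and every environment,
\begin{align}
P_{s,t}(x,y)&\le C\,\Gamma_{t-s}(x-y),\label{upper}\\
P_{s,t}(x,y)&\ge c/(t-s)&&\text{if }t-s\ge1\vee4|x-y|^2,\label{lower}\\
|P_{s,t}f(x)-P_{s,t}f(x')|&\le C\|f\|_{\ell^\infty}\big(|x-x'|/\sqrt{t-s}\big)^\theta&&\text{if }t-s\ge1.\label{nash}
\end{align}
\end{theorem}

Killing decreases the kernel, so \eqref{upper} holds in every $U$. Applying \eqref{upper} and the strong Markov property at the exit time from a ball gives
\begin{equation}\label{exit}
\PP\Big(\sup_{r\le t}|X_r-X_0|\ge R\Big)\le Ce^{-cR/\sqrt{1+t}} .
\end{equation}

\begin{lemma}\label{lem:bdry}
After decreasing $\theta$, the following hold in every lattice domain $U$, for $t-s\ge1$ and $x,x',y,y'\in\Z^2$.
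\begin{enumerate}
\item[(a)] $\sum_yP_{s,t}(x,y)\le C\big(d_U(x)/\sqrt{t-s}\big)^\theta$.
\item[(b)] $|P_{s,t}(x,y)-P_{s,t}(x',y')|\le C(t-s)^{-1}\big((|x-x'|+|y-y'|)/\sqrt{t-s}\big)^\theta$.
\item[(c)] If $f$ vanishes off $U$ and $|f(z)-f(z')|\le K|z-z'|^\theta$ on $\Z^2$, then $\|P_{s,t}f-f\|_{\ell^\infty}\le CK(t-s)^{\theta/2}$. The same holds for the transpose of $P_{s,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $U$ is finite and $x\in U$. Let $d=d_U(x)$ and choose $z\notin U$ with $|x-z|=d$. For an integer $r\ge1$, connectedness gives points $z_1,\dots,z_r\notin U$ with $|z_j-z|=j$.

Start the unkilled walk in $B_r(z)$, at any time, and let $J$ be the time it spends in $\{z_j\}$ during $[16r^2,17r^2]$. By \eqref{lower}, $\E J\ge cr$. Since $|z_i-z_j|\ge|i-j|$, the bound \eqref{upper} and the Markov property give
\[
\E J^2\le C\,\E J\int_0^{r^2}(1+\sigma)^{-1/2}d\sigma\le Cr\,\E J .
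\]
Hence $\PP(J>0)\ge c$. By \eqref{exit} there is a constant $L$ such that, with probability at least $c/2$, the walk leaves $U$ before reaching distance $Lr$ from $z$.

Iterating over $r=d,Ld,L^2d,\dots$, we see that the walk reaches distance $R$ from $z$ alive with probability at most $C(d/R)^{c}$. By \eqref{upper}, it is in $B_R(z)$ at time $t-s$ with probability at most $CR^2/(t-s)$. Take $R^2=d\sqrt{t-s}$.

(b) We first extend \eqref{nash} to $U$. Let $\ell=|x-x'|\in[1,\sqrt{t-s}]$ and $\rho^2=\ell\sqrt{t-s}$. If $d_U(x)\le2\rho$, part (a) bounds both terms. Otherwise put $\sigma=\ell\rho$ and write $P_{s,t}f=P_{t-\sigma,t}f'$, with $\|f'\|_{\ell^\infty}\le\|f\|_{\ell^\infty}$. By \eqref{exit}, removing the killing from $P_{t-\sigma,t}$ changes the values at $x$ and $x'$ by at most $C\|f\|_{\ell^\infty}e^{-c\sqrt{\rho/\ell}}$. Then \eqref{nash} bounds the difference by $C\|f\|_{\ell^\infty}(\ell/\rho)^{\theta/2}$. So \eqref{nash} holds in $U$ with a smaller exponent.

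Apply this to $f=P_{s,(s+t)/2}(\cdot,y)$, which is at most $C/(t-s)$. Transposition gives the estimate in $y$.

(c) $P_{s,t}f(x)$ is the expectation of $f$ at the position of the walk stopped on leaving $U$. Now use \eqref{exit}.
\end{proof}

From now on $\theta$ is fixed.

\subsection{Stability with respect to the environment}

For two environments $A,A'$ and a time interval $J$, put
\[
\varpi(x,R,J)=\sup\Big|\int_I\big(A_r(e)-A'_r(e)\big)dr\Big|,
\]
where the supremum is over edges $e$ in $B_R(x)$ and intervals $I\subset J$ of length at most one.

\begin{lemma}\label{lem:stab}
Let $P,P'$ be the kernels of $A,A'$ in the same lattice domain. If $b$ is a probability vector supported within distance $\sqrt{1+t-s}$ of $x$, then
\begin{equation}\label{stab1}
\|b^{T}(P_{s,t}-P'_{s,t})\|_{\ell^2}\le C\varpi(x,R,[s,t])\,\|b\|_{\ell^2}+Ce^{-cR/\sqrt{1+t-s}} .
\end{equation}
Moreover, for $1\le\tau\le t/2$ and all $y$,
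\begin{equation}\label{stab2}
|P_{0,t}(x,y)-P'_{0,t}(x,y)|\le C\Big[t^{-1}(\tau/t)^{\theta/2}+\tau^{-1}\varpi(x,R,[\tau,t])+e^{-cR/\sqrt t}\Big].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{exit}, replacing $A'$ with $A$ outside $B_R(x)$ costs only the last term of \eqref{stab1}. We may therefore assume that the bound by $\varpi$ holds on every edge. For $f\in\ell^2$ put $w_r=P_{s,r}f$ and $z_r=(P'_{r,t})^Tb$. Differentiating $\langle z_r,w_r\rangle$ gives
\[
\langle b,(P_{s,t}-P'_{s,t})f\rangle=-\int_s^t\sum_e(A_r-A'_r)(e)\,\nabla w_r(e)\,\nabla z_r(e)\,dr .
\]
The equation implies $\|\partial_r\nabla w_r\|_{\ell^2}\le C\|\nabla w_r\|_{\ell^2}$, and likewise for $z$. Integrating by parts in time, we find that an interval $I$ of length at most one contributes at most
\[
C\varpi\,\sup_I\|\nabla w_r\|_{\ell^2}\,\sup_I\|\nabla z_r\|_{\ell^2}.
\]
If $t-s\le1$, this is at most $C\varpi\|f\|_{\ell^2}\|b\|_{\ell^2}$. Otherwise cut $[s,t]$ into intervals with lengths in $[1/2,1]$. On each of them, the same differential inequality gives $\sup_I\|\nabla w_r\|_{\ell^2}^2\le C\int_I\|\nabla w_r\|_{\ell^2}^2dr$. The Cauchy-Schwarz inequality and the energy bound $2c_-\int_s^t\|\nabla w_r\|^2_{\ell^2}dr\le\|f\|_{\ell^2}^2$, with its analogue for $z$, prove \eqref{stab1}.

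Let $b_x$ be the uniform distribution on $B_{\sqrt\tau}(x)$. Since $P_{0,t}=P_{\tau,t}P_{0,\tau}$, parts (b) and (c) of Lemma \ref{lem:bdry} give
\[
P_{0,t}(x,y)=\langle b_x,P_{\tau,t}b_y\rangle+O\big(t^{-1}(\tau/t)^{\theta/2}\big),
\]
and the same for $P'$. As $\|b_x\|_{\ell^2}^2\le C/\tau$, \eqref{stab2} follows from \eqref{stab1}.
\end{proof}

\subsection{Extrema of the Gaussian free field}

Put $S(\psi)=\sum_{x\in D_N}e^{2\alpha(\psi(x)-m_N)}$. The following results are stated in our normalization.

\begin{theorem}\label{thm:gff}
Let $u$ be the DGFF in $D_N$.
\begin{enumerate}
\item[(a)] {\rm\cite[Theorem 2.1]{BL3}} There are $c_0>0$ and a probability measure $\nu_0$ on $[0,\infty)^{\Z^2}$, depending only on $a$, such that $\eta_N(u)\to\PPP(c_0Z^D\otimes e^{-\alpha h}dh\otimes\nu_0)$ in law.
\item[(b)] {\rm\cite[Theorem 2.6]{BL3}} The sequence $S(u)$ is tight.
\item[(c)] {\rm\cite[Theorem 1.1]{DZ}} For every $t$,
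\[
\lim_{r\to\infty}\limsup_{N\to\infty}\PP\big(\exists\,x,y\in H_t(u):r<|x-y|<N/r\big)=0 .
\]
\end{enumerate}
\end{theorem}

In \cite{BL3}, (a) is stated for the vague topology. No mass escapes, because the first two coordinates converge on $\overline D\times\R$ \cite{BL2} and the maximum is tight. In \cite{DZ}, (c) is stated for squares. To deduce the general case, enclose $D_N$ in a square of side $O(N)$. The DGFF in the square is $u$ plus an independent centered Gaussian field with nonnegative covariances, and the latter is nonnegative at any two given points with probability at least $1/4$.

Call a sequence of random fields $\psi$ on $D_N$ \emph{regular} if, for every $t\in\R$ and $z\in\Z^2$:
\begin{enumerate}
\item[(R1)] $\max\psi-m_N$ and $|H_t(\psi)|$ are tight;
\item[(R2)] the limit in (c) holds with $\psi$ in place of $u$;
\item[(R3)] $\max_{x\in H_t(\psi)}|\psi(x+z)-\psi(x)|$ is tight.
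\end{enumerate}
The DGFF is regular. Indeed, (R1) follows from (a) and (b). By (c), each point of $H_t(u)$ is at a tight distance from a local maximum in $H_t(u)$, so (R3) follows from (a). Since fields vanish off $D_N$, (R3) implies that for fixed $t$ and $R$, with probability tending to one, $B_R(x)\subset D_N$ for all $x\in H_t(\psi)$.

\section{Langevin dynamics}\label{sec:dyn}

Let $W_t(x)$, $x\in\Z^2$, be independent two sided Brownian motions, and let $\F_t$ be generated by their increments before time $t$. For a lattice domain $U$, let $(\phi^{U,s}_t)_{t\ge s}$ solve
\begin{equation}\label{sde}
d\phi_t(x)=\sum_{y\sim x}V'\big(\phi_t(y)-\phi_t(x)\big)dt+\sqrt2\,dW_t(x)\quad(x\in U),\qquad \phi_s=0,
\end{equation}
with $\phi_t=0$ off $U$. All these processes use the same noise. On $\Z^2$ the drift is globally Lipschitz in $\ell^2$ with weight $e^{-|x|}$, so the solution exists, is unique, and is the limit of finite volume solutions. For finite $U$, the measure $\mu_U$ is invariant.

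The \emph{environment of} a solution $\phi$ is $A_t(e)=V''(\nabla\phi_t(e))$. The difference of two solutions $\phi,\phi'$ solves the linear equation of Section \ref{sec:tools} in the environment $\int_0^1V''(\sigma\nabla\phi+(1-\sigma)\nabla\phi')d\sigma$. We denote the kernel of this environment by $\tilde P$.

\subsection{Basic estimates}

Let $U$ be finite and let $P$ be the kernel of the environment of $\phi^{U,s}$. The drift in \eqref{sde} is $C^1$ with bounded derivative. Hence the Malliavin derivative of $\phi^{U,s}_t(x)$ at $(r,y)$ is $\sqrt2P_{r,t}(x,y)$ \cite[Theorem 2.2.1]{Nu}. The mean of $\phi_t^{U,s}(x)$ vanishes, by the symmetry $W\mapsto-W$. The Clark-Ocone formula \cite[Proposition 1.3.14]{Nu} therefore reads
\begin{equation}\label{CO}
\phi^{U,s}_t(x)=\sqrt2\int_s^t\sum_y\E\big[P_{r,t}(x,y)\,\big|\,\F_r\big]\,dW_r(y).
\end{equation}

\begin{lemma}\label{lem:basic}
Let $s'\le s\le t$, and let $U\subset U'$ be lattice domains.
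\begin{enumerate}
\item[(a)] $\E\exp(\lambda\phi^{U,s}_t(x))\le\exp(C\lambda^2\log(2+t-s))$ for all $\lambda\in\R$.
\item[(b)] $\|\nabla\phi_t^{U,s'}(e)-\nabla\phi_t^{U,s}(e)\|_p\le C_p(1+t-s)^{-\theta/4}\sqrt{\log(2+s-s')}$.
\item[(c)] $\|\phi_t^{U',s}(x)-\phi_t^{U,s}(x)\|_p\le C_p(1+t-s)^2\exp\big(-c\,d_U(x)/\sqrt{1+t-s}\big)$ for $x\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{upper}, the quadratic variation of the integral \eqref{CO} is at most $C\log(2+t-s)$. This gives (a) for finite $U$, and Fatou's lemma gives it for $\Z^2$.

In (b), the difference of the two fields is $\tilde P_{s,t}\phi_s^{U,s'}$. For $x\sim x'$, the geometric mean of \eqref{upper} and Lemma \ref{lem:bdry}(b) gives the deterministic bound
\[
|\tilde P_{s,t}(x,y)-\tilde P_{s,t}(x',y)|\le C(1+t-s)^{-\theta/4}\,\Gamma_{t-s}(x-y).
\]
Now use (a) and Minkowski's inequality.

In (c), the difference solves the linear equation in $U$, with zero initial data and boundary data $\phi^{U',s}$. By Duhamel's formula and \eqref{upper}, its absolute value at $x$ is at most
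\[
C\int_s^t\sum_{y\in U,\ z\notin U,\ y\sim z}\Gamma_{t-r}(x-y)\,|\phi_r^{U',s}(z)|\,dr .
\]
Here $|x-y|\ge d_U(x)-1$, and (a) finishes the proof.
\end{proof}

\subsection{Loss of memory}

The next lemma takes the place of a regularity assumption on $V''$.

\begin{lemma}\label{lem:ito}
Let $t\ge2$, $M\ge1$, $0<\gamma\le1$ and $R\le t^M$, and let $J$ be a time interval of length at most $t$. Let $\phi,\phi'$ be solutions of \eqref{sde} defined on $J$ and started at most $t^M$ before the end of $J$. Suppose that their domains have the same intersection with $B_{R+2}(x)$, and that
\[
\|\nabla\phi_r(e)-\nabla\phi'_r(e)\|_p\le C_{p,M}\,t^{-\gamma}
\]
for all $p$, all $r\in J$ and all edges $e$ in $B_{R+2}(x)$. Then their environments satisfy $\|\varpi(x,R,J)\|_p\le C_{p,M,\gamma}\,t^{-\gamma/2}$ for all $p$.
\end{lemma}

\begin{proof}
Fix an edge $e$ in $B_R(x)$. If it does not meet the domains, the two environments agree on it. Otherwise $Y=\nabla\phi(e)$ and $Y'=\nabla\phi'(e)$ satisfy
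\[
dY=b\,dr+\sigma\,d\beta,\qquad dY'=b'\,dr+\sigma\,d\beta,
\]
with the same Brownian motion $\beta$ and the same $\sigma^2\in\{2,4\}$. The drift $b$ is a signed sum of terms $V'(\nabla\phi(e'))$ over edges $e'$ meeting $e$, and $b'$ is the same sum for $\phi'$. For $I=[r_1,r_2]$, It\^o's formula gives
\[
\frac{\sigma^2}2\int_IV''(Y)\,dr=V(Y_{r_2})-V(Y_{r_1})-\int_IV'(Y)\,b\,dr-\sigma\int_IV'(Y)\,d\beta .
\]
Subtract the same identity for $Y'$. The function $V'$ is Lipschitz and vanishes at $0$, and all gradients have $L^{2p}$ norm at most $C_{p,M}\sqrt{\log t}$ by Lemma \ref{lem:basic}(a). The H\"older and Burkholder inequalities then give, for $|I|\le1$,
\[
\Big\|\int_I\big(V''(Y)-V''(Y')\big)dr\Big\|_p\le C_{p,M}\,t^{-\gamma}\sqrt{\log t}.
\]
Restricting the endpoints of $I$ to a mesh of size $1/t$ changes $\varpi$ by $O(1/t)$. We are left with a maximum of at most $Ct^{CM}$ variables. For $q\ge p$, its $L^p$ norm is at most $Ct^{CM/q}$ times the largest of their $L^q$ norms. Take $q$ large.
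\end{proof}

For $S\ge0$, write $P^{U,S}_t$ for the kernel in $U$, from time $0$ to time $t$, of the environment of $\phi^{U,-S}$.

\begin{lemma}\label{lem:memory}
For $t\ge2$ and $0\le S\le t^M$,
\begin{equation}\label{memory}
\|P^{U,S}_t(x,y)-P_t^{U,0}(x,y)\|_p\le C_{p,M}\,t^{-\delta}\,\Gamma_t(x-y),
\end{equation}
where $\delta$ does not depend on $p$ or $M$. If $d_U(x)\ge2\sqrt t\log^2t$, the same bound holds for $P^{U,0}_t(x,y)-P^{\Z^2,0}_t(x,y)$.
\end{lemma}

\begin{proof}
We may assume that $t$ is large. It is enough to prove a bound $C_{p,M}t^{-1-\delta}$, since we can then take the geometric mean with \eqref{upper}. Let $\tau=t^{1-\theta/32}$ and $R=\sqrt t\log^2t$.

By Lemma \ref{lem:basic}(b), Lemma \ref{lem:ito} applies to $\phi^{U,-S}$ and $\phi^{U,0}$ on $J=[\tau,t]$ with $\gamma=\theta/8$. Thus \eqref{stab2} gives the bound $C_{p,M}t^{-1}(t^{-\theta^2/64}+t^{-\theta/32})$.

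For the second claim, \eqref{exit} allows us to remove the killing from $P_t^{U,0}(x,\cdot)$ at a cost of $Ce^{-c\log^2t}$. We then repeat the argument for $\phi^{U,0}$ and $\phi^{\Z^2,0}$, using Lemma \ref{lem:basic}(c).
\end{proof}

\subsection{Homogenization of the averaged kernel}

Let $Q^U_t=\E P_t^{U,0}$. Factor the kernel from time $0$ to time $s+t$ at time $s$, and use \eqref{memory} to restart the dynamics from zero at that time. The restarted kernel is independent of $\F_s$ and has mean $Q_t^U$. Hence
\begin{equation}\label{semigroup}
|Q^U_{s+t}-Q^U_tQ^U_s|(x,y)\le Ct^{-\delta}(\Gamma_t*\Gamma_s)(x-y),\qquad t\ge2,\quad 0\le s\le t^2 .
\end{equation}
On the whole lattice, $Q_t^{\Z^2}(x,y)=q_t(y-x)$ for a probability vector $q_t$ that is invariant under the symmetries of $\Z^2$. So $q_t$ is centered, and its covariance matrix is $\varsigma(t)I$ for some scalar $\varsigma(t)$.

\begin{lemma}\label{lem:a}
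There is $a=a(V)\in[c,C]$ such that $|\varsigma(t)-2at|\le Ct^{1-\delta}$ for $t\ge2$.
\end{lemma}

\begin{proof}
By \eqref{semigroup}, $|\varsigma(s+t)-\varsigma(s)-\varsigma(t)|\le Ct^{1-\delta}$ for $s\le t$ and $t\ge2$. Therefore $\lim_k2^{-k}\varsigma(2^kt)$ exists for all $t>0$, and for $t\ge2$ it differs from $\varsigma(t)$ by at most $Ct^{1-\delta}$. The limit is additive and nonnegative, hence linear in $t$. Finally, \eqref{upper} implies $ct\le\varsigma(t)\le Ct$ for large $t$.
\end{proof}

Let $p^U_t$ be the Dirichlet heat kernel of $a\Delta$ in $U$, and let $p_t(z)=p^{\Z^2}_t(0,z)$, which has covariance $2atI$. After a linear time change, the estimates of Section \ref{sec:tools} apply to these kernels.

\begin{proposition}\label{prop:hom}
For every finite lattice domain $U$, $t\ge2$ and $0\le S\le t^M$,
\[
\big\|\E[P^{U,S}_t(x,y)\mid\F_0]-p_t^U(x,y)\big\|_p\le C_{p,M}\,t^{-\delta}\,\Gamma_t(x-y).
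\]
\end{proposition}

\begin{proof}
The kernel $P^{U,0}_t$ is independent of $\F_0$. By \eqref{memory} and \eqref{upper}, it is therefore enough to show that $|Q_t^U-p_t^U|(x,y)\le Ct^{-1-c}$ for large $t$. In this proof $\delta\le1$ is a fixed exponent for which Lemma \ref{lem:memory}, \eqref{semigroup} and Lemma \ref{lem:a} hold. Set
\[
n=\lfloor t^{\delta/4}\rfloor,\quad \tau=t/n,\quad \sigma=n^{0.7}\tau,\quad k_0=\lceil n^{0.8}\rceil,\quad t_0=tn^{-\theta/100},\quad \rho=2\sqrt\sigma\log^2t .
\]
Note that $t\le\tau^2$, $\tau^{-\delta}\le n^{-3}$ and $t_0\ge2\sigma$. Fix $y$, and for $0\le k\le n$ put
\[
f_k=t_0\,p^U_{t_0+k\tau}(\cdot,y),\qquad e_k=Q^U_{k\tau}f_0-f_k .
\]
The functions $f_k=p^U_{k\tau}f_0$ are bounded by $C$, and $f_0$ is $\theta$-H\"older with constant $Ct_0^{-\theta/2}$. We estimate $e_n$ by a maximum principle.

\emph{Initial time.} By Lemma \ref{lem:bdry}(c), $\|e_{k_0}\|_{\ell^\infty}\le C(k_0\tau/t_0)^{\theta/2}\le Cn^{-\theta/20}$.

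\emph{Near the boundary.} If $k\ge k_0$ and $d_U(x)\le\rho$, Lemma \ref{lem:bdry}(a) gives
\[
|e_k(x)|\le C(\rho/\sqrt{k_0\tau})^\theta\le Cn^{-\theta/20}\log^2t .
\]

\emph{In the interior.} Let $d_U(x)>\rho$. By \eqref{semigroup},
\[
e_{k+1}=Q_\tau^Ue_k+(Q^U_\tau-p^U_\tau)f_k+O(\tau^{-\delta}).
\]
Let $\tilde f_k=p_\sigma*\big(t_0\,p^U_{t_0+k\tau-\sigma}(\cdot,y)\big)$. This is a free heat flow of a bounded function, so its discrete derivatives of order $j\le3$ are $O(\sigma^{-j/2})$. By \eqref{exit}, $\tilde f_k=f_k+O(1/t)$ on the set $\{d_U\ge\rho/2\}$, and a walk from $x$ leaves this set before time $\tau$ with probability $O(1/t)$. The second claim of Lemma \ref{lem:memory} then yields
\[
(Q^U_\tau-p^U_\tau)f_k(x)=(q_\tau-p_\tau)*\tilde f_k(x)+O(\tau^{-\delta}).
\]
The distributions $q_\tau$ and $p_\tau$ are centered. Their covariances differ by $O(\tau^{1-\delta})$, and their third absolute moments are $O(\tau^{3/2})$. A discrete Taylor expansion of $\tilde f_k$ bounds the right side by $C\tau^{-\delta}+C(\tau/\sigma)^{3/2}$. Thus
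\[
|e_{k+1}(x)|\le\|e_k\|_{\ell^\infty}+Cn^{-1.05}.
\]

Induction from $k_0$ to $n$ now gives $\|e_n\|_{\ell^\infty}\le Cn^{-\theta/25}$. Let $F=(Q_t^U-p_t^U)(x,\cdot)$, so that $e_n(x)=t_0\,(p^U_{t_0}F)(y)$. By Lemma \ref{lem:bdry}(b) and (c),
\[
|F(y)|\le t_0^{-1}|e_n(x)|+Ct^{-1}(t_0/t)^{\theta/2}\le Ct^{-1}\big(n^{-3\theta/100}+n^{-\theta^2/200}\big).\qedhere
\]
\end{proof}

\section{Coupling with the Gaussian free field}\label{sec:coupling}

Let $U$ be a finite lattice domain. For $T\ge0$ define
\[
h_T(x)=\sqrt2\int_{-\infty}^{-T}\sum_yp^U_{-r}(x,y)\,dW_r(y),\qquad \psi_T=h_T+\phi_0^{U,-T}.
\]
The field $u=h_0=\psi_0$ has covariance $2\int_0^\infty p^U_{2s}\,ds=(-a\Delta)^{-1}$, so it is a DGFF. For $T'\le T$, the field $\psi_{T'}-h_T$ depends only on the noise in $[-T,0]$, and is thus independent of $h_T$.

\begin{theorem}\label{thm:step}
There is $\delta>0$ such that for all finite lattice domains $U$, all $x\in U$, $T\ge2$ and $p<\infty$,
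\[
\|\psi_{2T}(x)-\psi_T(x)\|_p\le C_p\,T^{-\delta}.
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:basic}(a) we may assume that $T$ is large. Let $P$ and $P'$ be the kernels of the environments of $\phi^{U,-2T}$ and $\phi^{U,-T}$. Put $K_s=\E[P_{-s,0}(x,\cdot)\mid\F_{-s}]$, and define $K'_s$ in the same way. By \eqref{CO},
\[
\psi_{2T}(x)-\psi_T(x)=\sqrt2\int_{-2T}^0\sum_yG_{-r}(y)\,dW_r(y),\qquad
G_s=\begin{cases}K_s-p^U_s(x,\cdot),&T<s\le2T,\\ K_s-K'_s,&0\le s\le T.\end{cases}
\]
By the Burkholder and Minkowski inequalities, the squared $L^p$ norm is at most $C_p\int_0^{2T}\big\|\,\|G_s\|_{\ell^2}\big\|_p^2\,ds$.

For $s\ge T^{\theta/16}$, apply Proposition \ref{prop:hom} with $M=32/\theta$ to $K_s$ and, if $s\le T$, to $K'_s$. The integrand is at most $C_ps^{-2\delta}\|\Gamma_s\|_{\ell^2}^2\le C_ps^{-1-2\delta}$. So this range contributes at most $C_pT^{-\theta\delta/8}$.

For $s\le T^{\theta/16}$ we compare the two environments directly. Lemmas \ref{lem:basic}(b) and \ref{lem:ito} give $\|\varpi(x,T,[-T/2,0])\|_p\le C_pT^{-\theta/16}$. By \eqref{stab1} with $b=\delta_x$ and the conditional Jensen inequality, the integrand is at most $C_pT^{-\theta/8}$. This range contributes at most $C_pT^{-\theta/16}$.
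\end{proof}

\subsection{Pointwise bounds}

Let $T_0=0$ and $T_k=2^k$ for $k\ge1$. Write $\psi^k=\psi_{T_k}$ and $h^k=h_{T_k}$. Theorem \ref{thm:step}, together with Lemma \ref{lem:basic}(a) for $k=0$, gives
\begin{equation}\label{incr}
\|\psi^{k+1}(x)-\psi^k(x)\|_p\le C_p2^{-\delta k},\qquad k\ge0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:coupling}(a)]
By \eqref{incr}, $\phi=\lim_k\psi^k$ exists almost surely and in every $L^p$, and $\|\phi(x)-u(x)\|_p\le C_p$. Since $h_T\to0$, we also have $\phi=\lim_k\phi_0^{U,-T_k}$.

The solution started at time $-T$ from an independent sample $\xi$ of $\mu_U$ has law $\mu_U$ at time $0$. It differs from $\phi_0^{U,-T}$ by $\tilde P_{-T,0}\xi$, which tends to zero by \eqref{upper}. Hence $\phi$ has law $\mu_U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Let $\mathcal B_k=\{|\psi^{k+1}(x)-\psi^k(x)|>2^{-\delta k/2}\}$. This event is independent of $h^{k+1}$. By \eqref{incr}, $\PP(\mathcal B_k)\le C_q2^{-qk}$ for every $q$. If no $\mathcal B_k$ occurs, then $\phi(x)\le u(x)+C$. If $\mathcal B_k$ is the last one to occur, then $\phi(x)\le\psi^{k+1}(x)+C$. So for $0\le\lambda\le\Lambda/g$,
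\[
\E e^{\lambda\phi(x)}\le C_\Lambda\E e^{\lambda u(x)}+C_\Lambda\sum_{k\ge0}\E e^{\lambda h^{k+1}(x)}\ \E\Big[\exp\big(\lambda\phi_0^{U,-T_{k+1}}(x)\big);\mathcal B_k\Big]\le C_\Lambda\E e^{\lambda u(x)} .
\]
The last step uses $\Var h^{k+1}(x)\le\Var u(x)$, the Cauchy-Schwarz inequality and Lemma \ref{lem:basic}(a).

Put $d=d_U(x)$. By \eqref{upper}, Lemma \ref{lem:bdry}(a) and the asymptotics $p_r(0)=(4\pi ar)^{-1}+O(r^{-2})$,
\[
\Var u(x)\le\int_0^{d^2}p_r(0)\,dr+C\int_{d^2}^\infty r^{-1}(d/\sqrt r)^\theta dr\le g\log d+C .
\]
Apply Markov's inequality with $\lambda=s/(g\log d)$.
\end{proof}

\subsection{The coupling near the maximum}

From now on $U=D_N$.

\begin{proposition}\label{prop:near}
For every $t$, the sequence $\err_t(\phi,u)$ is tight, and for every $\epsilon>0$
\[
\lim_{k\to\infty}\limsup_{N\to\infty}\PP\big(\err_t(\phi,\psi^k)>\epsilon\big)=0 .
\]
\end{proposition}

This contains Theorem \ref{thm:coupling}(b).

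\begin{proof}
\emph{Step 1.} The function $S$ is convex. For each $n$, the fields $h^n,h^{n-1},\dots,h^0=u$ are partial sums of independent symmetric terms. L\'evy's reflection argument therefore gives
\begin{equation}\label{levy}
\PP\Big(\sup_kS(h^k)>K\Big)\le2\,\PP(S(u)>K).
\end{equation}
Indeed, stop at the largest $k\le n$ with $S(h^k)>K$. By convexity, $S$ exceeds $K$ at one of the two points $h^k\pm(u-h^k)$, and these have the same conditional law.

\emph{Step 2.} For an exponent $p$ to be chosen, define
\[
\Xi_k=\sum_{x\in D_N}\exp\Big(2\alpha\big(\max_{j\le k+1}\psi^j(x)-m_N\big)\Big)\,|\psi^{k+1}(x)-\psi^k(x)|^p .
\]
The fields $\psi^j-h^{k+1}$, $j\le k+1$, are jointly independent of $h^{k+1}$. By Lemma \ref{lem:basic}(a) and \eqref{upper}, they satisfy $\E e^{4\alpha(\psi^j-h^{k+1})(x)}\le2^{C(k+1)}$. The Cauchy-Schwarz inequality and \eqref{incr} give
\[
\E[\Xi_k\mid h^{k+1}]\le C_p\,2^{Ck-\delta pk}\,S(h^{k+1}).
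\]
Fix $p$ so large that the right side is at most $C4^{-k}S(h^{k+1})$, and let $\Theta=\sup_k2^k\Xi_k$. By \eqref{levy} and Markov's inequality,
\[
\PP(\Theta>K^2)\le2\,\PP(S(u)>K)+C/K .
\]
So $\Theta$ is tight in $N$, by Theorem \ref{thm:gff}(b).

\emph{Step 3.} The rest is deterministic. Suppose that $\Theta\le K$, and put $\epsilon_k(t)=(K2^{-k}e^{2\alpha t})^{1/p}$. By the definition of $\Xi_k$, for every $t$,
\begin{equation}\label{chain}
x\in H_t(\psi^j)\text{ for some }j\le k+1\quad\Longrightarrow\quad|\psi^{k+1}(x)-\psi^k(x)|\le\epsilon_k(t).
\end{equation}
Choose $k_1=k_1(K,t)$ with $\sum_{k\ge k_1}\epsilon_k(t+2)\le1$. Suppose that $x\in H_{t+1}(\psi^j)$ for some $j$. This is the case for every $x\in H_t(\phi)$.

If $j>k_1$, downward induction with \eqref{chain} shows that $x\in H_{t+2}(\psi^{k_1})$. In either case, at most $k_1$ further downward steps show that $x\in H_{t'}(\psi^0)$, for some $t'=t'(K,t)$. We can now apply \eqref{chain} with $j=0$ and all $k$. This gives
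\[
\err_t(\phi,\psi^k)\le\sum_{i\ge k}\epsilon_i(t')\qquad\text{for every }k\ge0,
\]
and both claims follow.
\end{proof}

\section{Convergence of the extremal process}\label{sec:conv}

We write ``with high probability'' for a probability that can be made as close to one as we wish, for all large $N$, by the choice of the parameters being introduced.

\subsection{Geometry of the near-maxima}

\begin{lemma}\label{lem:reg}
The field $\phi$ is regular. Moreover, for every $t$,
\[
\lim_{\epsilon\to0}\limsup_{N\to\infty}\PP\big(\exists\,x\ne y\text{ in }H_t(\phi):|\phi(x)-\phi(y)|\le\epsilon\big)=0 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{prop:near}, for each $t$ there is $t'$ such that with high probability $H_t(\phi)\subset H_{t'}(u)$ and $H_t(u)\subset H_{t'}(\phi)$. Together with the tightness of $\err_t(\phi,u)$, this transfers (R1) and (R2) from $u$ to $\phi$. For (R3), note that with high probability $H_{t'}(u)+z\subset H_{t''}(u)$ for some $t''$, and use the tightness of $\err_{t''}(\phi,u)$.

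Condition on the field outside a site $y$. Then $\phi(y)$ has a density $\rho$ with $(-\log\rho)''\le4c_+$. It follows that $\rho(s+r)+\rho(s-r)\ge2e^{-2c_+r^2}\rho(s)$, and hence that $\rho(s)\le C\int_{s-1}^{s+1}\rho$. So on $[m_N-t,\infty)$ the density is at most $C$ times the conditional probability that $y\in H_{t+1}(\phi)$.

If $|H_{t+1}(\phi)\setminus\{y\}|\le K$, a near tie involving $y$ forces $\phi(y)$ into a subset of this half line of measure at most $2K\epsilon$. The probability of a near tie together with $|H_{t+1}(\phi)|\le K$ is therefore at most
\[
CK\epsilon\sum_y\PP\big(y\in H_{t+1}(\phi),\ |H_{t+1}(\phi)|\le K+1\big)\le CK(K+1)\epsilon .
\]
We conclude by (R1).
\end{proof}

\subsection{Finite range approximation}

Fix $T=T_k$. We have $h_T=p_T^Uv$, where
\[
v=\sqrt2\int_{-\infty}^{-T}p^U_{-T-r}\,dW_r
\]
is a DGFF in $U=D_N$ that is independent of the noise after time $-T$.

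Let $X$ be the walk with generator $a\Delta$, and let $\tau_R$ be its exit time from $B_R(X_0)$. Let $\pi_R$ be the law of $X_{T\wedge\tau_R}-X_0$. Take standard Gaussian variables $\chi_x$, independent of each other and of $W$, and define on $\Z^2$
\[
\zeta_R(x)=\phi_0^{B_R(x),-T}(x)+R^{-1}\chi_x,\qquad \psi_{T,R}=\pi_R*v+\zeta_R .
\]
The field $\zeta_R$ is stationary and independent of $v$. Its restrictions to sets at mutual distance more than $2R$ are independent. By Lemma \ref{lem:basic}(a), its exponential moments are bounded uniformly in $R\ge1$. The variables $\chi_x$ serve only to exclude ties.

\begin{lemma}\label{lem:finite}
Fix $T$ and $t$.
\begin{enumerate}
\item[(a)] There is $t'$, independent of $R$, such that $H_t(\psi_T)\cup H_t(\psi_{T,R})\subset H_{t'}(v)$ with high probability.
\item[(b)] For every $\epsilon>0$, $\ \lim_{R\to\infty}\limsup_{N\to\infty}\PP(\err_t(\psi_T,\psi_{T,R})>\epsilon)=0$.
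\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each of the two fields has the form $\bar v+\xi$. Here $\bar v$ is $p_T^Uv$ or $\pi_R*v$, and $\xi$ is independent of $v$ with $\E e^{3\alpha\xi(x)}\le C_T$. By Jensen's inequality and the symmetry of the kernels,
\[
S(\bar v)\le S(v)+|D_N|e^{-2\alpha m_N}\le S(v)+1
\]
for large $N$. A union bound and Markov's inequality give
\begin{equation}\label{twoexp}
\PP\big(H_t(\bar v+\xi)\not\subset H_s(\bar v)\,\big|\,v\big)\le C_Te^{3\alpha t}\sum_{x\in D_N\setminus H_s(\bar v)}e^{3\alpha(\bar v(x)-m_N)}\le C_Te^{3\alpha t-\alpha s}\big(S(v)+1\big).
\end{equation}
For large $s$ this is small with high probability.

With probability $e^{-4aT}$ the walk does not jump before time $T$. Therefore
\[
\bar v(x)-m_N\le e^{-4aT}\big(v(x)-m_N\big)+(\max v-m_N)_+ .
\]
The last term is tight, so with high probability $H_s(\bar v)\subset H_{t'}(v)$ for a suitable $t'$.

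(b) By (a), it is enough to estimate the difference on $H=H_{t'}(v)$. By regularity of $v$ we may assume that $|H|\le K$ and that $B_{R+1}(x)\subset D_N$ for all $x\in H$. The set $H$ is independent of $\phi_0^{U,-T}$ and $\zeta_R$. So Lemma \ref{lem:basic}(c) shows that $\max_H|\phi_0^{U,-T}-\zeta_R|$ tends to zero in probability as $R\to\infty$, uniformly in $N$.

For the Gaussian parts, Dynkin's formula gives, for $x\in H$,
\[
|p_T^Uv(x)-\pi_R*v(x)|\le a\sum_{z:\,x+z\in D_N}k_R(z)\,|\Delta v(x+z)|,\qquad k_R(z)=\E_0\int_{T\wedge\tau_R}^T1_{\{X_r=z\}}\,dr .
\]
Here $\sum_zk_R(z)\le T\,\PP(\tau_R<T)\to0$ as $R\to\infty$. The term $z=0$ is negligible by (R3).

For $y\in D_N$, the variable $\Delta v(y)$ is centered Gaussian with variance $4/a$, and it is independent of $(v(w))_{w\ne y}$. Hence for $z\ne0$,
\[
\E\Big[1_{\{|H|\le K\}}\sum_{x\in H,\ x+z\in D_N}|\Delta v(x+z)|\Big]\le C\sum_x\PP\big(x\in H,\ |H\setminus\{x+z\}|\le K\big)\le C(K+1).
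\]
Multiplying by $k_R(z)$ and summing over $z$ completes the proof.
\end{proof}

Combining Lemma \ref{lem:finite}(b) with Proposition \ref{prop:near}, both at level $t+1$, we obtain for all $t$ and $\epsilon>0$
\begin{equation}\label{approx}
\lim_{k\to\infty}\limsup_{R\to\infty}\limsup_{N\to\infty}\PP\big(\err_t(\phi,\psi_{T_k,R})>\epsilon\big)=0 .
\end{equation}

By a \emph{test function} we now mean a nonnegative continuous function $f$ with compact support in $\overline D\times\R\times[-\infty,\infty]^{\Z^2}$ that depends on finitely many coordinates of $\omega$. For $\mathfrak c\ge0$ and a probability measure $\nu$, put
\[
\mathcal L_{\mathfrak c,\nu}(f)=\E\exp\Big(-\mathfrak c\int\big(1-e^{-f(x,h,\omega)}\big)\,Z^D(dx)\,e^{-\alpha h}dh\,\nu(d\omega)\Big).
\]
This is the Laplace functional of $\PPP(\mathfrak cZ^D\otimes e^{-\alpha h}dh\otimes\nu)$.

Fix $T$, $R$ and $r$, and write $\psi=\psi_{T,R}$. For each local maximum $x$ of $v$, let $x^*$ be the maximizer of $\psi$ on $B_r(x)\cap D_N$. Define
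\[
\tilde\eta_N=\sum_{x\text{ local maximum of }v}\delta_{x/N}\otimes\delta_{\psi(x^*)-m_N}\otimes\delta_{\psi(x^*)-\psi(x^*+\cdot)} .
\]

\begin{lemma}\label{lem:marks}
There are $\mathfrak c\in(0,\infty)$ and $\nu$, depending only on $V,T,R,r$, such that $\E e^{-\langle\tilde\eta_N,f\rangle}\to\mathcal L_{\mathfrak c,\nu}(f)$ for every test function $f$.
\end{lemma}

\begin{proof}
Let $f$ vanish for $h\le-t$. For large $N$, every local maximum $x$ of $v$ satisfies $\psi(x^*)\le v(x)+\max_{B_r(x)}\zeta_R$. As in \eqref{twoexp}, the local maxima outside $H_s(v)$ contribute to $\langle\tilde\eta_N,f\rangle$ with conditional probability at most $C_{T,r}e^{3\alpha t-\alpha s}S(v)$. We may thus restrict to $x\in H_s(v)$ and let $s\to\infty$ at the end. With probability tending to one, $B_r(x)\subset D_N$ for all these $x$.

Distinct local maxima are almost surely more than $r_N$ apart. So for large $N$, given $v$, the restrictions of $\zeta_R(x+\cdot)$ to a fixed ball are independent and identically distributed as $x$ runs over the local maxima. By Theorem \ref{thm:gff}(a), the process $\eta_N(v)$ with these marks converges to
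\[
\PPP\big(c_0Z^D\otimes e^{-\alpha h}dh\otimes\nu_0\otimes\operatorname{Law}(\zeta_R)\big).
\]

For an atom $(x/N,h,\omega,\zeta)$ of the marked process we have $\psi(x+\cdot)-m_N=h+Y$, where $Y=\zeta-\pi_R*\omega$. Let $Y^*=\max_{B_r(0)}Y$, attained at $z^*$. Under $\nu_0\otimes\operatorname{Law}(\zeta_R)$ the maximizer is almost surely unique, thanks to the variables $\chi$. Hence the map
\[
(h,\omega,\zeta)\mapsto\big(h+Y^*,\ Y^*-Y(z^*+\cdot)\big)
\]
is almost everywhere continuous. It sends $c_0e^{-\alpha h}dh\otimes\nu_0\otimes\operatorname{Law}(\zeta_R)$ to $\mathfrak c\,e^{-\alpha h}dh\otimes\nu$, where
\[
\mathfrak c=c_0\,\E e^{\alpha Y^*},\qquad \nu(\cdot)=\frac{\E\big[e^{\alpha Y^*};\ Y^*-Y(z^*+\cdot)\in\cdot\,\big]}{\E e^{\alpha Y^*}} .
\]
Since $\omega\ge0$, we have $Y^*\le\max_{B_r(0)}\zeta$, and so $\mathfrak c<\infty$. The mapping theorem for Poisson processes finishes the proof.
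\end{proof}

\subsection{Proof of Theorems \ref{thm:max} and \ref{thm:process}}

\emph{Step 1: matching the atoms.} Let $f$ be a test function and let $\epsilon>0$. We claim that if $k$ is large, then $R$ is large, and then $r$ is large, the process $\tilde\eta_N$ built with $T=T_k$ satisfies
\begin{equation}\label{match}
\limsup_{N\to\infty}\PP\big(|\langle\eta_N(\phi),f\rangle-\langle\tilde\eta_N,f\rangle|>\epsilon\big)\le\epsilon .
\end{equation}
Suppose that $f$ vanishes for $h\le-t$ and depends only on $\omega|_{B_L(0)}$. We choose parameters in the following order, so that each statement holds with high probability.
\begin{enumerate}
\item[(i)] By Lemma \ref{lem:reg}, choose $K$ and $t_1\ge t+2$ such that $|H_{t+2}(\phi)|\le K$ and the $L$-neighborhood of $H_{t+2}(\phi)$ lies in $H_{t_1}(\phi)$.
\item[(ii)] By the same lemma, choose $\gamma\le1/2$ such that the values of $\phi$ on $H_{t+2}(\phi)$ differ pairwise by more than $2\gamma$. We also require that $f$ change by at most $\epsilon/K$ when each of its arguments changes by at most $2\gamma$.
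\item[(iii)] By \eqref{approx}, choose $k$ and then $R$ such that $\psi=\psi_{T_k,R}$ satisfies $\err_{t_1}(\phi,\psi)\le\gamma$.
\item[(iv)] By Lemma \ref{lem:finite}(a), choose $t'$ such that $H_{t+2}(\phi)\subset H_{t+3}(\psi)\subset H_{t'}(v)$.
\item[(v)] By (R2), choose $r$ such that any two points of $H_{t'}(v)$ are at distance at most $r$ or at least $N/r$.
\end{enumerate}
Work on the intersection of these events, with $N$ so large that $2r<r_N<N/r$ and $r/N\le\gamma$. The set $H_{t'}(v)$ splits into groups of diameter at most $r$, at mutual distance more than $r_N$. Each group $G$ contains exactly one local maximum $x_G$ of $v$, and $B_r(x_G)\cap H_{t'}(v)=G$.

Let $y_G$ be the maximizer of $\phi$ on $G$. Call $G$ \emph{active} if $y_G\in H_{t+1}(\phi)$. There are at most $K$ active groups, and the local maxima of $\phi$ in $H_{t+1}(\phi)$ are exactly the points $y_G$ with $G$ active.

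For an active group, $x_G^*=y_G$. Indeed, $\psi(x_G^*)\ge\psi(y_G)$, so (iii) gives $\phi(x_G^*)\ge\phi(y_G)-2\gamma$. Thus $x_G^*\in H_{t+2}(\phi)\cap B_r(x_G)\subset G$, and (ii) forces $x_G^*=y_G$.

Conversely, let $x$ be a local maximum of $v$ with $x^*\in H_t(\psi)$. Then $x^*\in H_{t+1}(\phi)$, so $x^*$ belongs to an active group $G$. Since $v(x)\ge v(x^*)$ and $|x-x^*|\le r$, we have $x=x_G$.

It follows that both sums in \eqref{match} can be indexed by the active groups. By (i) and (iii), the arguments of $f$ in corresponding terms differ by at most $2\gamma$. This proves \eqref{match}.

\emph{Step 2: the limit.} The parameters in Step 1 can be chosen to serve finitely many test functions at once. Take a countable family of test functions that is dense among the nonnegative continuous functions with compact support. By \eqref{match} and Lemma \ref{lem:marks}, there are pairs $(\mathfrak c_j,\nu_j)$ such that, for every $f$ in this family,
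\[
\lim_{j\to\infty}\limsup_{N\to\infty}\big|\E e^{-\langle\eta_N(\phi),f\rangle}-\mathcal L_{\mathfrak c_j,\nu_j}(f)\big|=0 .
\]
Along a subsequence, $\mathfrak c_j\to c_V\in[0,\infty]$, and $\nu_j$ converges weakly to a probability measure $\nu_V$ on the compact space $[-\infty,\infty]^{\Z^2}$.

The value $c_V=\infty$ is excluded by the tightness of $|H_t(\phi)|$. The value $c_V=0$ is excluded by the tightness of $\max\phi-m_N$, because the global maximum gives an atom of $\eta_N(\phi)$. Therefore $\mathcal L_{\mathfrak c_j,\nu_j}(f)\to\mathcal L_{c_V,\nu_V}(f)$. Since $\eta_N(\phi)$ is vaguely tight by (R1), it converges vaguely in law, along the full sequence $N\to\infty$, to $\PPP(c_VZ^D\otimes e^{-\alpha h}dh\otimes\nu_V)$.

For given $D$, this limit law determines $(c_V,\nu_V)$. The parameters in Step 1 can also be chosen to serve two choices of $(D,D_N,r_N)$ at once. Hence $c_V$ and $\nu_V$ depend only on $V$.

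\emph{Step 3: the cluster law and the maximum.} The atoms of $\eta_N(\phi)$ satisfy $\omega(0)=0$ and $\omega\ge0$ on $B_{r_N}(0)$. So $\nu_V$-almost surely $\omega(0)=0$ and $\omega\ge0$. By (R3), $\omega$ is almost surely finite.

Fix $s>0$. The condition that $\omega(z)<s$ for some $|z|>r$ is open. By (R2) and the portmanteau theorem, the probability that the limit process has an atom with $h>0$ satisfying this condition tends to zero as $r\to\infty$. Hence $\omega(z)\to\infty$ as $|z|\to\infty$, $\nu_V$-almost surely.

The limit is thus carried by $\overline D\times\R\times\R^{\Z^2}$, and by (R1) no mass escapes to $h=+\infty$. This upgrades vague convergence to the convergence stated in Theorem \ref{thm:process}.

Finally, $\max\phi-m_N\le t$ exactly when $\eta_N(\phi)$ has no atom with $h>t$. Theorem \ref{thm:max} follows. \qed

\begin{remark}\label{rem:C11}
Suppose only that $V$ is even, that $V'$ is Lipschitz, and that $c_-\le V''\le c_+$ almost everywhere. Mollify $V$ with an even kernel to obtain potentials $V_j$ satisfying \eqref{V} with the same $c_\pm$, and pass to a subsequence along which $a(V_j)$ converges to some $a$. As $V_j'\to V'$ uniformly, the finite volume dynamics converge in every $L^p$.

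The constants in Lemma \ref{lem:basic}(a), (c) and Theorem \ref{thm:step} depend only on $c_\pm$ and $p$. So these estimates hold for $V$ in finite domains. The arguments after Theorem \ref{thm:step} use only these estimates, the linear equation for the difference of two solutions, and the bound $V''\le c_+$ in the sense of distributions. Hence Theorems \ref{thm:max}--\ref{thm:tail} hold for $V$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AD} S. Armstrong and P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. arXiv:2203.14926.

\bibitem{AW} S. Armstrong and W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75, 2022.

\bibitem{BGH} N. Barashkov, T. S. Gunaratnam and M. Hofstetter. Multiscale coupling and the maximum of $\mathcal P(\phi)_2$ models on the torus. arXiv:2207.13673.

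\bibitem{BH} R. Bauerschmidt and M. Hofstetter. Maximum and coupling of the sine-Gordon field. \emph{Ann. Probab.} 50, 2022.

\bibitem{BW} D. Belius and W. Wu. Maximum of the Ginzburg-Landau fields. \emph{Ann. Probab.} 48, 2020. arXiv:1610.04195.

\bibitem{BL1} M. Biskup and O. Louidor. Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 345, 2016.

\bibitem{BL2} M. Biskup and O. Louidor. Conformal symmetries in the extremal process of two-dimensional discrete Gaussian free field. \emph{Comm. Math. Phys.} 375, 2020.

\bibitem{BL3} M. Biskup and O. Louidor. Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} 330, 2018. arXiv:1606.00510.

\bibitem{BDG} E. Bolthausen, J.-D. Deuschel and G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. \emph{Ann. Probab.} 29, 2001.

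\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69, 2016.

\bibitem{BZ} M. Bramson and O. Zeitouni. Tightness of the recentered maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 65, 2012.

\bibitem{BCS} S. Buchholz, C. Cotar and F. Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

\bibitem{CF} J. G. Conlon and A. Fahim. Strong convergence to the homogenized limit of parabolic equations with random coefficients. \emph{Trans. Amer. Math. Soc.} 367, 2015.

\bibitem{DZ} J. Ding and O. Zeitouni. Extreme values for two-dimensional discrete Gaussian free field. \emph{Ann. Probab.} 42, 2014.

\bibitem{FGP} F. Flandoli, M. Gubinelli and E. Priola. Well-posedness of the transport equation by stochastic perturbation. \emph{Invent. Math.} 180, 2010.

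\bibitem{FS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg-Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.

\bibitem{GOS} G. Giacomin, S. Olla and H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.

\bibitem{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.

\bibitem{HZ} M. Hofstetter and O. Zeitouni. The Liouville model in the $L^1$ phase: coupling and extreme values. arXiv:2508.15689.

\bibitem{M} J. Miller. Fluctuations for the Ginzburg-Landau $\nabla\phi$ interface model on a bounded domain. \emph{Comm. Math. Phys.} 308, 2011.

\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.

\bibitem{Nu} D. Nualart. \emph{The Malliavin Calculus and Related Topics}, second edition. Springer, 2006.

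\bibitem{SWZ} F. Schweiger, W. Wu and O. Zeitouni. Tightness of the maximum of Ginzburg-Landau fields. arXiv:2403.11500.

\bibitem{W} W. Wu. Local central limit theorem for gradient field models. arXiv:2202.13578.

\bibitem{WZ} W. Wu and O. Zeitouni. Subsequential tightness of the maximum of two dimensional Ginzburg-Landau fields. \emph{Electron. Commun. Probab.} 24, 2019.

\end{thebibliography}

\end{document}
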